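\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sO}{\mathcal O}
\newcommand{\sU}{\mathcal U}
\newcommand{\eps}{\varepsilon}

\begin{document}
\setcounter{tocdepth}{1}
\title{Torsion orders of very general hypersurfaces at large primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The torsion order of a Fano hypersurface of degree $d$ divides $d!$. For a very general complex hypersurface of degree $d$ in $\P^d$, we prove that these two integers have the same $p$-adic valuation at all primes $p\ge(2+o(1))\sqrt{d\log_2d}$, with at most one exception. We also prove that their quotient is at most $C^d$ for an absolute constant $C$. Both results have versions for higher Fano index. The second extends to complete intersections, to torsion orders of higher level, and to every characteristic.
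\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

The torsion order $\Tor(X)$ of a smooth projective variety over an algebraically closed field is the least positive integer whose product with the diagonal of $X$ decomposes in the Chow group. It equals $1$ for stably rational varieties, and it divides the degree of every unirational parametrization. If $X\subset\P^{n+r}$ is a Fano complete intersection of multi-degree $(d_1,\dots,d_r)$, a construction of Roitman shows that $\Tor(X)$ divides $\prod_\nu d_\nu!$ \cite[Proposition 4.1]{CL}. We ask how much of this number is needed when $X$ is very general.

Chatzistamatiou and Levine \cite[Theorem 7.2]{CL}, building on work of Koll\'ar \cite{Ko} and Totaro \cite{To}, proved in characteristic zero that a prime power $p^m$ divides $\Tor(X)$ if
\[
d_\nu\ge p^m\left\lceil\frac{n+r+1-(d_1+\dots+d_r)+d_\nu}{p^m+1}\right\rceil
\]
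for some $\nu$, provided that $n\geq 3$ and that $p$ is odd or $n$ is even. For hypersurfaces of degree $d\ge4$, Schreieder \cite{Sch} obtained every integer $m\le d-\log_2n$ that is invertible in the base field. Lange and Schreieder \cite{LS} enlarged the range of dimensions, and Lange and Zhang \cite{LZ} treated complete intersections. Recently the inequality $\Tor(X)>1$ has been proved in arbitrarily large dimension, for $d\ge5$ by Hotchkiss \cite{Ho} and for $d=4$ by B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ}.

The divisors of $\Tor(X)$ found in these papers are at most the largest degree $d$. Together they give no more than $\operatorname{lcm}(1,\dots,d)=\exp((1+o(1))d)$. In particular they detect a prime $p>\sqrt d$ at most once, while $d!$ contains it $\lfloor d/p\rfloor$ times. Our first result determines the exact exponent for large primes.

\begin{introthm}[Theorem \ref{thm:exact}]
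Let $X\subset\P^{n+1}$ be a very general hypersurface of degree $d$, with $2\le d\le n+1$, in characteristic zero. Put $g=\lceil\log_2(n+2)\rceil$. For every prime
\[
p\ge2\sqrt{dg}+2(g+1)\log_2d
\]
we have
\[
\ord_p((d-1)!)\le\ord_p\Tor(X)\le\ord_p(d!).
\]
Thus $\ord_p\Tor(X)=\ord_p(d!)$ for all these primes, except possibly for one prime dividing $d$.
\end{introthm}

For example, take $d=n+1=10^6$. Then $\Tor(X)$ and $d!$ have the same $p$-primary part for all primes $p>10^4$. The exact power of the prime $10007$ dividing $\Tor(X)$ is $10007^{99}$.

The second result bounds the total loss at the remaining primes. It also applies to the torsion orders $\Tor^{(i)}$ of level $i$ introduced in \cite{CL}, which divide $\Tor=\Tor^{(0)}$.

\begin{introthm}[Theorem \ref{thm:factorial}]
There is an absolute constant $C$ with the following property. Let $X\subset\P^{n+r}$ be a very general complete intersection of multi-degree $(d_1,\dots,d_r)$, with $\sum_\nu d_\nu\le n+r$, in any characteristic. Write $d_\nu=i_\nu+e_\nu$ with integers $i_\nu\ge0$ and $e_\nu\ge2$. Put $i=\sum i_\nu$, $e=\sum e_\nu$ and $\rho=(n+r-i)/e$. Then
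\[
\Tor^{(i)}(X)\ge\frac{e_1!\cdots e_r!}{(C\log(3\rho))^{e}}.
\]
\end{introthm}

For hypersurfaces with $n/d$ bounded, Roitman's bound is therefore correct up to a factor exponential in $d$. For hypersurfaces of index one we get $\Tor^{(i)}(X)\ge(d-i)!/C_0^{\,d-i}$ for all $i\le d-2$, with $C_0$ absolute.

We do not determine $\Tor(X)$ completely. The exponents of the small primes, and of a large prime dividing $d$, are only bounded. Equality with $d!$ cannot hold in all dimensions (Remark \ref{rem:linear}). Also, the theorem of \cite{CL} holds at level $n-2$, where our second theorem gives no information.

We use the specialization method of Voisin \cite{Vo} and Colliot-Th\'el\`ene and Pirutka \cite{CTP}, with affine special fibers as in \cite{LS}. The obstruction is a Milnor symbol, which we measure by valuations of higher rank. Our equations contain a product of $s$ polynomials of degree slightly larger than $p$. Each is a perturbed subform of a Fermat--Pfister form; these forms appear in \cite{KM} and were first applied to torsion orders in \cite{Sch}. At infinity, each factor makes its own part of the symbol divisible by $p$, so the whole symbol becomes divisible by $p^s$.

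The remaining problem is the degree taken up by the coefficients of these forms. For the second theorem we distribute the variables among the factors by means of an expanding graph. For the first, we gain the last factor $p$ from the other side of the equation. We then use the Frobenius identity in characteristic $p$ to make the coefficients on that side linear.

The paper has five sections. Section \ref{sec:tor} collects the facts about torsion orders that we need, and Section \ref{sec:symbols} proves a divisibility criterion. The factors of our equations are studied in Section \ref{sec:blocks}. We prove the second theorem in Section \ref{sec:ci} and the first in Section \ref{sec:exact}.

\section{Torsion orders}\label{sec:tor}

All torsion orders in this paper are geometric. Let $X$ be a smooth, projective, geometrically integral variety over a field. We denote by $\Tor^{(i)}(X)$ the least positive integer $T$ for which there is a rational equivalence
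\begin{equation}\label{eq:dec}
T\cdot\Delta_X\sim\gamma+\gamma'
\end{equation}
over the algebraic closure. Here $\gamma$ is supported on $X\times D$ for a proper closed subset $D$, and $\gamma'$ is supported on $Z\times X$ for a closed subset $Z$ of dimension at most $i$. We use the following results of \cite{CL}.
\begin{enumerate}
\item $\Tor^{(i+1)}(X)$ divides $\Tor^{(i)}(X)$, and these numbers do not change under extension of the base field \cite[Lemmas 1.3 and 1.10]{CL}.
\item In a smooth projective family over an excellent regular local ring, $\Tor^{(i)}$ of the special fiber divides $\Tor^{(i)}$ of the generic fiber \cite[Lemma 1.5]{CL}. In such a family over a smooth variety, a very general fiber has the same $\Tor^{(i)}$ as the generic fiber \cite[Corollary 1.6]{CL}.
\item If $X\subset\P^{n+r}$ is a smooth complete intersection of multi-degree $(d_1,\dots,d_r)$ with $n\ge1$ and $\sum d_\nu\le n+r$, then $\Tor(X)$ divides $\prod d_\nu!$ \cite[Proposition 4.1]{CL}.
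\end{enumerate}
As usual, \emph{very general} means outside a countable union of proper closed subsets of the parameter space. From now on we write $d_*=(d_1,\dots,d_r)$ and $N=n+r$, and we assume $n\ge1$ and $\sum d_\nu\le N$.

\begin{lemma}\label{lem:one}
Suppose that $M$ divides $\Tor^{(i)}(X)$ for one smooth complete intersection $X\subset\P^N_F$ of multi-degree $d_*$ over a field $F$. Then the same holds for the very general one, both in the characteristic of $F$ and in characteristic zero.
\end{lemma}

\begin{proof}
Consider the parameter scheme of smooth complete intersections, either over the prime field of $F$ or over $\Z$. Apply (1) and (2) to its local ring at the point defined by $X$.
\end{proof}

\begin{remark}\label{rem:linear}
Suppose that a smooth hypersurface $X=\{f=0\}$ of degree $d\ge2$ over an algebraically closed field contains a linear space $\Lambda\cong\P^{d-2}$. This is always so for $n\gg d$. Then $\Tor(X)$ divides $(d-1)!$.

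Indeed, let $x$ be the generic point of $X$, and write $f(x+ty)=\sum_{l=1}^{d-1}f_l(y)t^l$ for $y\in\Lambda$. The locus $f_1=\dots=f_{d-2}=0$ in $\Lambda$ carries a zero-cycle of degree $(d-2)!$. For a point $y$ of this locus, the line through $x$ and $y$ cuts out the class $(d-1)x+y$ on $X$. The class of a line section and the class of $y$ both come from the base field. Hence so does $(d-1)!\,x$.
\end{remark}

\section{Symbols and specialization}\label{sec:symbols}

Fix an algebraically closed field $k$ and an indeterminate $\eps$. By a \emph{valued field} we mean a field $E\supset k(\eps)$ with a valuation $v$ that is trivial on $k$, has finitely generated value group $\Gamma$, and satisfies $v(\eps)>0$. The rank of $v$ is arbitrary. In inequalities we write the valuation multiplicatively, so that $|x|<|y|$ means $v(x)>v(y)$. An element $x\in E$ is \emph{bounded} if $|x|\le|\eps|^{-l}$ for some integer $l$. The bounded elements form a subring containing $k(\eps)$.

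Let $\bar\Gamma=\Gamma/(\Gamma\cap\Q v(\eps))$, which is a free abelian group, and let $\bar v:E^\times\to\bar\Gamma$ be the induced map. For $f_1,\dots,f_j\in E^\times$ we set
\[
[f_1,\dots,f_j]=\bar v(f_1)\wedge\dots\wedge\bar v(f_j)\in\textstyle\bigwedge^j\bar\Gamma .
\]
A primitive vector $(c_1,\dots,c_j)\in\Z^j$ is part of a basis. Therefore, for $m\in\Z$ and $\lambda\in\bar\Gamma$,
\begin{equation}\label{eq:primitive}
\sum_lc_l\bar v(f_l)=m\lambda\quad\Longrightarrow\quad[f_1,\dots,f_j]\in m\lambda\wedge\textstyle\bigwedge^{j-1}\bar\Gamma .
\end{equation}

\begin{definition}
Polynomials $P_1,\dots,P_r\in k[\eps][z_1,\dots,z_N]$ form a \emph{limit of multi-degree $d_*$} if there are $\tilde P_\nu\in k[\eps,\tau][z_1,\dots,z_N]$ with $\tilde P_\nu\equiv P_\nu$ modulo $\tau$, and a polynomial change of coordinates of $\A^N$ over $k[\tau,\tau^{-1}]$ after which each $\tilde P_\nu$ has degree at most $d_\nu$.
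\end{definition}

Polynomials with $\deg P_\nu\le d_\nu$ form such a limit. The greater generality is needed only in Section \ref{sec:exact}.

\begin{proposition}\label{prop:criterion}
Let $P_1,\dots,P_r$ be a limit of multi-degree $d_*$, let $f_1,\dots,f_j\in k[\eps][z_1,\dots,z_N]$ with $j\geq 1$, and let $M\ge1$. Define
\[
U=\{P_1=\dots=P_r=0,\ f_1\cdots f_j\ne0\}\subset\A^N_{k[\eps]},
\]
and put $\kappa=k((t_1))\cdots((t_j))$. Assume the following.
\begin{enumerate}
\item[(a)] For every valued field $E$ and every $x\in U(E)$ such that $[f_1(x),\dots,f_j(x)]$ is not divisible by $M$, the coordinates of $x$ and the elements $f_l(x)^{-1}$ are bounded.
\item[(b)] The fiber of $U$ over $\eps=0$ has a $\kappa$-point $\bar x$ with $f_l(\bar x)=t_l$ for all $l$, at which the Jacobian matrix of the $P_\nu$ with respect to $z_1,\dots,z_N$ has rank $r$.
\end{enumerate}
Then $M$ divides $\Tor^{(j-1)}$ of the very general complete intersection of multi-degree $d_*$ in $\P^N$, both in the characteristic of $k$ and in characteristic zero.
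\end{proposition}

\begin{proof}
\emph{Step 1: the degeneration.} Put $K=k((\eps))$. Let $Q_1,\dots,Q_r$ be affine equations, in the new coordinates, of a smooth complete intersection of multi-degree $d_*$ over $k$. For large $l$, replacing $\tilde P_\nu$ by $\tilde P_\nu+\tau^lQ_\nu$ preserves the congruence $\tilde P_\nu\equiv P_\nu$. Only finitely many members of the pencil spanned by the systems $\tilde P$ and $Q$ fail to be smooth complete intersections in $\P^N$. We may thus assume that the $\tilde P_\nu$, homogenized to degree $d_\nu$ in the new coordinates, define a smooth complete intersection $X$ over $K((\tau))$.

In the old coordinates, let
\[
\sU=\{\tilde P_1=\dots=\tilde P_r=0,\ f_1\cdots f_j\ne0\}\subset\A^N_{K[[\tau]]}.
\]
Its generic fiber is open in $X$ and its special fiber is $U_K$. Put $T=\Tor^{(j-1)}(X)$. By Lemma \ref{lem:one} it suffices to show that $M\mid T$.

A decomposition \eqref{eq:dec} with $\dim Z\le j-1$ exists over a finite extension $F$ of $K((\tau))$. The residue field of the valuation ring $\sO$ of $F$ is finite over $K$, so it has the form $K'=k((\pi))$. By Cohen's theorem $\sO\cong K'[[\tau']]$. Let $Z_0\subset U_{K'}$ be the special fiber of the closure of $Z\cap\sU_F$ in $\sU_\sO$. Then $\dim Z_0\le j-1$.

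\emph{Step 2: an invariant of zero-cycles.} Put $L=\kappa((\pi))\supset K'$. Every finite extension $L'$ of $L$ is an iterated complete discretely valued field with last residue field $k$, and its composite valuation has value group $\Z^{j+1}$. The iterated residue map in Milnor $K$-theory,
\[
\partial_{L'}:K^M_{j+1}(L')\to\Z,
\]
sends a symbol to the determinant of the values of its entries, up to a fixed sign. Residues commute with norms for complete discretely valued fields \cite[Proposition 7.4.1]{GS}, so $\partial_L\circ N_{L'/L}=\partial_{L'}$. For a closed point $x$ of $U_L$ we set
\[
\phi(x)=\partial_{L(x)}\{\pi,f_1(x),\dots,f_j(x)\}.
\]
We claim that $\phi$ induces a homomorphism $\CH_0(U_L)\to\Z/M$.

Let $C\subset U_L$ be a closed integral curve, $\bar C$ its regular proper model, and $\psi\in L(C)^\times$. Weil reciprocity \cite[Proposition 2.2]{Rost} gives
\[
\sum_{y\in\bar C}\partial_{L(y)}\partial_y\{\psi,\pi,f_1,\dots,f_j\}=0 .
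\]
The points $y$ lying over $C$ contribute $\pm\phi(\operatorname{div}\psi)$ in total. At any other point $y$, one of the coordinates or one of the $f_l^{-1}$ has a pole. This function is unbounded for the valuation $v$ of $L(C)$ obtained by composing $\ord_y$ with the valuation of $L(y)$. By (a), applied to the generic point of $C$, the element $[f_1,\dots,f_j]$ is divisible by $M$. Since $v(\pi)\in\Q v(\eps)$, so is $v(\psi)\wedge v(\pi)\wedge v(f_1)\wedge\dots\wedge v(f_j)$. Up to sign this is the contribution of $y$, and the claim follows.

Moreover, $\phi$ vanishes on every closed point $x$ of $(Z_0)_L$. Indeed, $f_1(x),\dots,f_j(x)$ satisfy a nontrivial polynomial relation over $K'$. Two nonzero terms of the relation have the same value, so $v(\pi),v(f_1(x)),\dots,v(f_j(x))$ are linearly dependent.

\emph{Step 3: conclusion.} By (b) and Hensel's lemma, $\bar x$ lifts to $\kappa[[\pi]]$. This gives a point $x\in U(L)$ with $\phi(x)=\pm1$, at which the Jacobian matrix has rank $r$. A second application of Hensel's lemma lifts $x$ to a section of $\sU$ over $\sO'=L[[\tau']]\supset\sO$. Let $F'$ be the quotient field of $\sO'$, and let $\tilde x\in X(F')$ be the generic point of the section.

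Let \eqref{eq:dec} act on $\tilde x$ as a correspondence. As $X$ is smooth and projective, we find that $T[\tilde x]$ is rationally equivalent to a cycle supported on $Z_{F'}$. Restrict this relation to $\sU_{F'}$ and apply the specialization map $\CH_0(\sU_{F'})\to\CH_0(U_L)$ of \cite[\S20.3]{Fu}, which does not require properness. It follows that $T[x]$ is rationally equivalent to a cycle supported on $(Z_0)_L$. Applying $\phi$ gives $T\equiv0$ modulo $M$.
\end{proof}

\section{Two auxiliary polynomials}\label{sec:blocks}

In this section the variables take values in a valued field. A finite set of variables written inside a bracket stands for the list of its elements. The order affects only the sign, and all entries of a bracket are assumed to be nonzero.

The first polynomial controls a set of variables from above and below. For a set $A$ of $h\ge0$ variables and a further element $b$, put
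\[
G(A,b)=b\prod_{a\in A}a-1-\sum_{a\in A}a^{h+1}.
\]

\begin{lemma}\label{lem:G}
Suppose that $[A,G(A,b)]\ne0$. Then $|b|\ge1$, and every squarefree monomial $\mu$ of degree $l$ in $A$ satisfies $|b|^{-1}\le|\mu|\le|b|^l$.
\end{lemma}

\begin{proof}
The elements $\bar v(a)$ are linearly independent, so the terms of $S=1+\sum a^{h+1}$ have distinct values. Hence $\bar v(S)$ lies in the span of the $\bar v(a)$, and $|S|=R^{h+1}$, where $R$ is the maximum of $1$ and the $|a|$. If $|b\prod a|<|S|$, then $v(G(A,b))=v(S)$ and the bracket vanishes. Therefore $|b|\prod|a|\ge R^{h+1}$. This implies $|b|\ge R\ge1$ and $|b\mu|\ge1$. Finally, $|\mu|\le R^l\le|b|^l$.
\end{proof}

The second polynomial is the source of divisibility. Let $A'$ be a set of $g\ge1$ variables, and let $J$ be a set of at most $2^g$ other variables. Choose $w\in J$ and distinct squarefree monomials $\mu_z$ in $A'$, one for each $z\in J$. The \emph{block} of exponent $m$ attached to $(A',J,w)$ is
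\[
F=w+\eps\sum_{z\in J}\mu_zz^m .
\]
Its degree is at most $m+g$.

\begin{lemma}\label{lem:F}
Put $R=\max_{z\in J}|z|$. Suppose that $m\ge2g+3$, that $R>|\eps|^{-1}$, and that $R^{-2}\le|\mu_z|\le R^{2g}$ for all $z\in J$. Then
\[
[A',F]\in m\lambda\wedge\textstyle\bigwedge^{g}\bar\Gamma,
\]
where $\lambda$ is an integral combination of elements $\bar v(z)$ with $z\in J$ and $|z|^m\ge R$.
\end{lemma}

\begin{proof}
The maximum of the $|\mu_zz^m|$ is at least $R^{m-2}$. Every $z$ for which it is attained satisfies $|z|^m\ge R^{m-2-2g}\ge R$. Also $|\eps|R^{m-2}>R^{m-3}\ge|w|$.

If the maximum is attained by a single $z$, then $\bar v(F)-\bar v(\mu_z)=m\bar v(z)$. If it is attained by two variables $z$ and $z'$, then $\bar v(\mu_z)-\bar v(\mu_{z'})=m(\bar v(z')-\bar v(z))$. In either case the left side is a combination of the values of the entries of $[A',F]$, with coefficients in $\{0,\pm1\}$ that are not all zero. Now apply \eqref{eq:primitive}.
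\end{proof}

\section{Torsion order for complete intersections: a factorial lower bound}\label{sec:ci}

A block containing all the variables requires $g$ to be about $\log_2N$, which is too expensive for small primes. We therefore put only a few variables in each block. The choice is made by the usual random construction of expanding bipartite graphs, which goes back to Pinsker \cite{Pi}.

\begin{lemma}\label{lem:graph}
Let $V$ be a nonempty finite set, let $B$ be a set with $s\ge1$ elements, and let $m\ge2$. Put
\[
D=\lceil\#V/s\rceil,\qquad\delta=2+\lceil m\log(15D)\rceil,\qquad q=\lceil(1-1/m)s\rceil .
\]
There are subsets $J_\beta\subset V$, for $\beta\in B$, with at most $D\delta$ elements each, such that every nonempty $S\subset V$ meets $J_\beta$ for at least $\min(\#S+1,q)$ indices $\beta$.
\end{lemma}

\begin{proof}
After enlarging $V$ we may assume $\#V=Ds$. Choose maps $\sigma_1,\dots,\sigma_\delta:V\to B$ independently and uniformly among those whose fibers all have $D$ elements. Put $J_\beta=\bigcup_l\sigma_l^{-1}(\beta)$.

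If the conclusion fails, then for some $t$ with $1\le t<q$ there are subsets $S\subset V$ and $B'\subset B$, both with $t$ elements, such that $\sigma_l(S)\subset B'$ for all $l$. For a given pair this has probability at most $(t/s)^{t\delta}$. The number of pairs is $\binom{Ds}{t}\binom st\le(7.5\,Ds^2/t^2)^t$. Since $t/s<1-1/m$, we have $(t/s)^{\delta-2}\le1/(15D)$. The probability of failure is therefore at most $\sum_{1\le t<q}2^{-t}<1$.
\end{proof}

For the rest of this section, $X\subset\P^N$ is a very general complete intersection of multi-degree $d_*$ in any characteristic. We write $d_\nu=i_\nu+e_\nu$ with $i_\nu\ge0$ and $e_\nu\ge2$, and we put $i=\sum i_\nu$, $e=\sum e_\nu$ and $\rho=(N-i)/e$. Note that $\rho\ge1$.

\begin{proposition}\label{prop:power}
Let $m\ge2$ be an integer, put $g=\lceil5\log_2(\rho m)\rceil$, and suppose that $m\ge2g+3$. Then $m^q$ divides $\Tor^{(i)}(X)$ for some integer $q\ge0$ with
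\[
q\ge\sum_{\nu=1}^r\left\lfloor\frac{e_\nu-2}{m+2g}\right\rfloor-\frac e{m^2}.
\]
\end{proposition}

\begin{proof}
Let $s_\nu=\lfloor(e_\nu-2)/(m+2g)\rfloor$ and $s=\sum s_\nu$. We may assume $s>e/m^2$, since otherwise $q=0$ will do. Take $q=\lceil(1-1/m)s\rceil$. As $s\le e/m$, we have $q\ge s-e/m^2$.

Let $B$ be the disjoint union of sets $B_\nu$ with $s_\nu$ elements. Among the $N$ coordinates choose disjoint sets $A_\nu$ of $i_\nu+gs_\nu$ variables. Inside $A_\nu$ choose disjoint subsets $A'_\beta$ of $g$ variables, for $\beta\in B_\nu$. Let $V$ be the set of the remaining coordinates, and choose distinct variables $y_\nu,b_\nu,w_\beta\in V$. These choices are possible because
\begin{equation}\label{eq:count}
i_\nu+2+s_\nu(m+2g)\le d_\nu
\end{equation}
and $\sum d_\nu\le N$.

Take the sets $J_\beta$ of Lemma \ref{lem:graph}, and for $\beta\in B_\nu$ add $w_\beta$ and $b_\nu$ to $J_\beta$. To bound their size, put $\xi=\rho m$, so that $\xi\ge m\ge13$. Since $\#V\le\rho e$, we have $D\le\rho m^2+1\le2\xi^2$ and $\delta\le3+\xi\log(30\xi^2)\le\xi^2$. Hence $\#J_\beta\le2\xi^4+2\le\xi^5\le2^g$. We can thus form the block $F_\beta$ of exponent $m$ attached to $(A'_\beta,J_\beta,w_\beta)$. Put
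\[
G_\nu=G(A_\nu,b_\nu),\qquad P_\nu=y_\nu G_\nu\prod_{\beta\in B_\nu}F_\beta-1 .
\]
By \eqref{eq:count}, $\deg P_\nu\le d_\nu$. Let $f_1,\dots,f_j$ be the list consisting of the variables in the sets $A_\nu$, the $G_\nu$, and the $F_\beta$. Then $j-1\ge i$. It remains to check the hypotheses of Proposition \ref{prop:criterion} with $M=m^q$.

For (b), note that $F_\beta=w_\beta$ when $\eps=0$. We assign the prescribed values $t_l$ to the variables in the $A_\nu$ and to the $w_\beta$. We then choose $b_\nu$ so that $G_\nu$ has its prescribed value, solve $P_\nu=0$ for $y_\nu$, and set the other variables equal to zero. The matrix of derivatives with respect to the $y_\nu$ is diagonal and invertible at this point.

For (a), take a point of $U$ over a valued field at which $\omega=[f_1,\dots,f_j]$ is not divisible by $m^q$. In particular $\omega\ne0$, so Lemma \ref{lem:G} applies to each $G_\nu$. Let $S\subset V$ be the set of variables with unbounded value. Suppose that $S$ is nonempty, and let $\beta_1,\dots,\beta_t$ be the indices for which $J_\beta$ meets $S$.

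For such an index $\beta\in B_\nu$, the maximum $R$ of $|z|$ over $J_\beta$ exceeds all powers of $|\eps|^{-1}$, and $|b_\nu|\le R$. By Lemma \ref{lem:G}, the hypotheses of Lemma \ref{lem:F} hold. Any variable $z\in J_\beta$ with $|z|^m\ge R$ belongs to $S$. Since the brackets $[A'_\beta,F_\beta]$ use disjoint parts of our list, we obtain
\[
\omega=m^t\lambda_1\wedge\dots\wedge\lambda_t\wedge\omega',
\]
with all $\lambda_l$ in the subgroup generated by the $\bar v(z)$, $z\in S$. As $\omega\ne0$, we have $t\le\#S$. Lemma \ref{lem:graph} then gives $t\ge q$, a contradiction.

Thus all variables in $V$ are bounded. By Lemma \ref{lem:G}, the variables in the $A_\nu$ and their inverses are bounded. The $G_\nu$ and $F_\beta$ are then bounded, and the equations $P_\nu=0$ show that their inverses are bounded too.
\end{proof}

\begin{theorem}\label{thm:factorial}
There is an absolute constant $C$ such that
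\[
\Tor^{(i)}(X)\ge\frac{e_1!\cdots e_r!}{(C\log(3\rho))^{e}} .
\]
\end{theorem}

\begin{proof}
All implied constants are absolute. For a prime $p$ put $g_p=\lceil5\log_2(\rho p)\rceil$, so that $g_p\le8(\log(3\rho)+\log p)$. There is an absolute constant $C_1\ge2$ such that $p\ge2g_p+3$ for all $p>p_0:=C_1\log(3\rho)$. Applying Proposition \ref{prop:power} to these primes gives
\[
\log\Tor^{(i)}(X)\ge\sum_{\nu=1}^r\ \sum_{p_0<p\le e_\nu}\left(\frac{e_\nu}p-\frac{2g_pe_\nu}{p^2}-2\right)\log p-O(e).
\]
We use the estimates of Mertens and Chebyshev in the form
\[
\sum_{p\le x}\frac{\log p}p=\log x+O(1),\qquad\sum_{p\le x}\log p=O(x),\qquad\sum_{p>x}\frac{\log p}{p^2}=O(1/x).
\]
The last one and the convergence of $\sum(\log p)^2/p^2$ show that $\sum_{p>p_0}g_p\log p/p^2=O(1)$. The inner sum is therefore at least $e_\nu(\log e_\nu-\log p_0-O(1))$. This remains true when $e_\nu\le p_0$ and the sum is empty. Summing over $\nu$ and using $e_\nu!\le e_\nu^{e_\nu}$ finishes the proof.
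\end{proof}

\section{The very general hypersurface at large primes}\label{sec:exact}

\begin{theorem}\label{thm:exact}
Let $X\subset\P^{n+1}$ be a very general hypersurface of degree $d$, with $2\le d\le n+1$, in characteristic zero. Put $g=\lceil\log_2(n+2)\rceil$, and let $p$ be a prime with
\[
p\ge2\sqrt{dg}+2(g+1)\log_2d .
\]
Then $\ord_p((d-1)!)\le\ord_p\Tor(X)\le\ord_p(d!)$. In particular, $\ord_p\Tor(X)=\lfloor d/p\rfloor$ if $p$ does not divide $d$.
\end{theorem}

The upper bound is Roitman's. Put $s=\lfloor(d-1)/p\rfloor$. Since $p^2>d$, we have $s=\ord_p((d-1)!)$, and we must show that $p^s$ divides $\Tor(X)$. We may assume $s\ge1$. Put
\[
\ell=\lfloor\log_2p\rfloor,\qquad h=sg+(g+1)\ell .
\]
We have $4sg<4gd/p\le2\sqrt{dg}$ and $\ell\le\log_2d$. Hence
\begin{equation}\label{eq:room}
p>2h+2sg .
\end{equation}
In particular $n+1\ge d>p>8$, so that $g\ge4$ and $p>4g\ge2g+3$. We will apply Proposition \ref{prop:criterion} with $k=\bar{\mathbb F}_p$ and $M=p^s$.

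\subsection{The equation}
Among the $n+1$ coordinates choose a set $A$ of $h$ variables. Divide it into subsets $A_0,\dots,A_{s-1}$ of $g$ variables each, and further variables $u_{\alpha,l}$ for $0\le\alpha\le g$ and $1\le l\le\ell$. Write $A_0=\{x_1,\dots,x_g\}$. Let $V$ be the set of the remaining coordinates, and choose distinct variables $x_0,b,y,w_1,\dots,w_{s-1}\in V$. There are enough variables by \eqref{eq:room}.

Put $G=G(A,bx_0)$. For $1\le\beta\le s-1$ let
\[
F_\beta=w_\beta+\eps\sum_{z\in V}\mu_{\beta,z}z^p
\]
be the block of exponent $p$ attached to $(A_\beta,V,w_\beta)$. Since $\#V+1\le2^g$, we can choose distinct squarefree monomials $\mu_*$ and $\mu_{0,z}$, for $z\in V$, in the variables $A_0$. We arrange that $\mu_{0,x_0}=1$. With $c=2(sp+2g+2)$, define
\[
H=x_0\Bigl(\mu_*+\eps^c\sum_{z\in V}\mu_{0,z}z^{sp}\Bigr),\qquad P=yG\prod_{\beta=1}^{s-1}F_\beta-H .
\]
Let $f_1,\dots,f_j$ be the list consisting of the variables in $A$ and the polynomials $G,F_1,\dots,F_{s-1},H$.

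\begin{lemma}\label{lem:ab}
These data satisfy conditions \textup{(a)} and \textup{(b)} of Proposition \ref{prop:criterion} with $M=p^s$.
\end{lemma}

\begin{proof}
When $\eps=0$ we have $F_\beta=w_\beta$ and $H=x_0\mu_*$. Assign the prescribed values $t_l$ to the variables in $A$ and to the $w_\beta$. Choose $x_0$, and then $b$, so that $H$ and $G$ have their prescribed values. Solve $P=0$ for $y$ and set the other variables equal to zero. At this point $\partial P/\partial y=G\prod w_\beta\ne0$, which proves (b).

For (a), take a point of $U$ over a valued field at which $\omega=[f_1,\dots,f_j]$ is not divisible by $p^s$. Put $R=\max_{z\in V}|z|$. Since $\omega\ne0$, Lemma \ref{lem:G} applies and gives $1\le|bx_0|\le R^2$. It follows that
\begin{equation}\label{eq:sizes}
R\ge1,\qquad|x_0|\ge R^{-1},\qquad R^{-2}\le|a|\le R^2,\qquad R^{-2}\le|\mu|\le R^{2g}
\end{equation}
for all $a\in A$ and for each of the monomials $\mu$ chosen above.

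We claim that exactly one of the terms $\mu_*$ and $\eps^c\mu_{0,z}z^{sp}$ of $H/x_0$ has the largest absolute value. Suppose that two of them do. Then $\bar v(\mu)-\bar v(\mu')\in p\bar\Gamma$ for two distinct squarefree monomials $\mu,\mu'$ in $A_0$. By \eqref{eq:primitive}, the bracket $[A_0]$ is divisible by $p$. Moreover $|\eps^c\mu_{0,z}z^{sp}|\ge|\mu_*|$ for some $z$. By \eqref{eq:sizes} this gives $|\eps|^cR^{sp+2g+2}\ge1$, that is, $R\ge|\eps|^{-2}$. Lemma \ref{lem:F} now shows that each of the $s-1$ brackets $[A_\beta,F_\beta]$ is divisible by $p$. Thus $p^s$ divides $\omega$, a contradiction. This proves the claim.

The claim and \eqref{eq:sizes} yield $|H|\ge|\eps|^cR^{sp-3}$. On the other hand $|y|\le R$, $|G|\le R^{2h+2}$ and $|F_\beta|\le R^{p+2g}$. The equation $P=0$ therefore implies
\[
R^{\,p-2h-2(s-1)g-6}\le|\eps|^{-c}.
\]
The exponent on the left is positive, by \eqref{eq:room} and $g\ge4$. Hence all variables in $V$ are bounded. By \eqref{eq:sizes}, the variables in $A$ and their inverses are bounded. The lower bound on $|H|$ shows that $H^{-1}$ is bounded. The equation $P=0$ then shows the same for $G^{-1}$ and the $F_\beta^{-1}$.
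\end{proof}

\subsection{Lowering the degree}
Because of the coefficients $x_0\mu_{0,z}$, the degree of $H$ may exceed $d$. We make each of these coefficients the limit of a coordinate. The variables $u_{\alpha,l}$ were included for this purpose, and this is the only step that uses the characteristic of $k$.

\begin{lemma}\label{lem:degree}
The polynomial $P$ is a limit of degree $d$.
\end{lemma}

\begin{proof}
Keep $x_0$ and the variables in $A_0,\dots,A_{s-1}$ as coordinates. Put $\tilde u_{\alpha,0}=x_\alpha$ for $0\le\alpha\le g$, and replace the other coordinates by
\begin{align*}
\tilde u_{\alpha,l}&=\tilde u_{\alpha,l-1}^{\,2}+\tau^{p+1}u_{\alpha,l}&&(0\le\alpha\le g,\ 1\le l\le\ell),\\
\tilde z&=x_0\mu_{0,z}+\tau z&&(z\in V,\ z\ne x_0).
\end{align*}
This is a triangular change of coordinates over $k[\tau,\tau^{-1}]$. In the rest of the proof, degrees refer to the new coordinates, while congruences are taken in the polynomial ring over $k[\eps,\tau]$ in the old coordinates. Each $u_{\alpha,l}$ has degree $2$, and each $z\in V$ has degree at most $g+1$.

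We have $\tilde u_{\alpha,l}\equiv x_\alpha^{2^l}$ modulo $\tau^{p+1}$. Let $z\in V$ with $z\ne x_0$. The binary expansion of $p$ gives a monomial $\sigma_z$ in the $\tilde u_{\alpha,l}$, $0\le l\le\ell$, such that
\[
\sigma_z\equiv(x_0\mu_{0,z})^p\pmod{\tau^{p+1}},\qquad\deg\sigma_z\le(g+1)(\ell+1)\le2h<p .
\]
In characteristic $p$ we have $\tilde z^{\,p}=(x_0\mu_{0,z})^p+\tau^pz^p$. Hence
\[
\Phi_z=\tau^{-p}(\tilde z^{\,p}-\sigma_z)
\]
is a polynomial in $\tau$ and the old coordinates. It is congruent to $z^p$ modulo $\tau$, and it has degree $p$. For $z=x_0$ put $\tilde z=x_0$ and $\Phi_z=x_0^p$. Since $\mu_{0,x_0}=1$, we have $\tilde z\equiv x_0\mu_{0,z}$ modulo $\tau$ for every $z\in V$. Define
\[
\tilde F_\beta=w_\beta+\eps\sum_{z\in V}\mu_{\beta,z}\Phi_z,\qquad
\tilde H=x_0\mu_*+\eps^c\sum_{z\in V}\tilde z\,\Phi_z^{\,s},
\]
and $\tilde P=yG\prod_\beta\tilde F_\beta-\tilde H$. Then $\tilde P\equiv P$ modulo $\tau$.

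It remains to count degrees. We have $\deg\tilde H\le sp+1$ and $\deg\tilde F_\beta\le p+g$. The product of the variables in $A$ has degree $2h-sg$, and $bx_0$ has degree at most $g+2$. Each $a^{h+1}$ with $a\in A$ has degree at most $2h+2$. So $\deg G\le2h+2$. By \eqref{eq:room},
\[
\deg\Bigl(yG\prod_\beta\tilde F_\beta\Bigr)\le(g+1)+(2h+2)+(s-1)(p+g)\le sp+1 .
\]
Thus $\deg\tilde P\le sp+1\le d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
By Lemmas \ref{lem:ab} and \ref{lem:degree} and Proposition \ref{prop:criterion}, $p^s$ divides $\Tor^{(j-1)}(X)$. This number divides $\Tor(X)$.
\end{proof}

\begin{remark}
By Proposition \ref{prop:criterion}, the assertion of Theorem \ref{thm:exact} for a given prime $p$ also holds for the very general hypersurface in characteristic $p$.
\end{remark}

\end{document}
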